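\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Div}{div}
\newcommand{\G}{\mathbb G}
\newcommand{\g}{\mathfrak g}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Sharp geometric rigidity of isometries\\ on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Friesecke--James--M\"uller rigidity estimate for Sobolev mappings of a John domain in an arbitrary Carnot group, for all $1<p<\infty$. The estimate holds for a closed group of linear isometries if and only if that group contains no reflection. In particular, no assumption on orientation is needed unless the Carnot group has a Euclidean factor. As a consequence, $(1+\varepsilon)$-quasi-isometries of a group of step $s$ are within $\varepsilon^{1/s}+\varepsilon$ of an isometry in the uniform norm and within $\varepsilon$ in the Sobolev norms. Both orders are sharp.

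\vspace{0.5cm}\noindent\textbf{2020 Mathematics Subject Classification:} 22E30, 53C17.

\vspace{0.2cm}\noindent\textbf{Keywords:} Carnot group, geometric rigidity, quasi-isometry, Piola identity, John domain
\end{abstract}

\section{Introduction}

A geometric rigidity theorem says that a mapping whose differential is close to the set of rotations must be close to a single rigid motion. In $\mathbb R^n$ there are two kinds of such theorems. F.~John \cite{john} and Yu.~G.~Reshetnyak \cite{resh} treated mappings whose distortion is at most $1+\varepsilon$ at every point. Friesecke, James and M\"uller \cite{FJM} removed all pointwise assumptions: on a bounded Lipschitz domain $U$, every Sobolev mapping $F$ admits a rotation $A$ with
\begin{equation}\label{eq:FJM}
\|DF-A\|_{p,U}\le C\|\dist(DF,SO(n))\|_{p,U}.
\end{equation}
They considered $p=2$; for $1<p<\infty$ see \cite{CS}. Analogues for two incompatible wells are proved in \cite{CM,DS}. Borken \cite{borken} recently reduced such estimates for compact manifolds of matrices to two qualitative rigidity properties.

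In sub-Riemannian geometry the results known to us are of the first kind and concern the Heisenberg groups $\mathbb H^n$. Arcozzi and Morbidelli \cite{AM} obtained small powers of $\varepsilon$ on $\mathbb H^1$. The sharp orders are $\sqrt\varepsilon+\varepsilon$ for the mapping and $\varepsilon$ for its horizontal differential. They were found by Isangulova and Vodopyanov \cite{IV} for $n>1$, under the assumption that the Jacobian keeps its sign, and by Isangulova \cite{I} for $n=1$. Linear Korn inequalities on $\mathbb H^n$ are given in \cite{Ikorn}. Here we prove \eqref{eq:FJM} on every Carnot group and determine when an assumption on orientation is needed.

Let $\G$ be a Carnot group with Lie algebra $\g=V_1\oplus\dots\oplus V_s$, dimension $N$, homogeneous dimension $\nu=\sum i\dim V_i$ and dilations $\delta_r$. A scalar product on $V_1$ defines the Carnot--Carath\'eodory distance $d$. We write $\pi\colon\G\to V_1$ for the canonical projection and put $d^H(x,y)=|\pi(x)-\pi(y)|$.

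Let $K$ be the compact group of graded automorphisms of $\g$ that are orthogonal on $V_1$. A graded endomorphism is determined by its restriction to $V_1$, so we regard $K$ as a subgroup of $O(V_1)$. Norms and distances of such maps refer to the operator norm on $V_1$, but determinants are always taken on all of $\g$. Put $K^\pm=\{A\in K:\det A=\pm1\}$. We call $A\in K$ a \emph{reflection} if $A-I$ has rank one \emph{on $\g$}. The group $K$ contains a reflection exactly when $\G$ has a \emph{Euclidean factor}, that is, when $V_1$ contains a nonzero central vector (Lemma~\ref{lem:K}).

A bounded domain $U\subset\G$ is a \emph{John domain} with inner radius $\alpha$, outer radius $\beta\ge\alpha$ and centre $x_*$ if each $x\in U$ is joined to $x_*$ by a unit speed curve $\gamma\colon[0,l]\to U$ with $\gamma(0)=x$, $l\le\beta$ and $\dist(\gamma(t),\partial U)\ge\alpha t/l$. Balls are John domains with $\alpha=\beta$. The horizontal differential $D_hF$ and the Pansu differential $DF$ of a Sobolev mapping are recalled in Section~\ref{sec:sob}.

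Our main result is as follows.

\begin{theorem}\label{th:main}
Let $1<p<\infty$, and let $\Sigma$ be a closed subgroup of $K$ without reflections. Let $U\subset\G$ be a John domain with radii $\alpha$ and $\beta$. For every $F\in W^1_{1,\loc}(U,\G)$ there is $A\in\Sigma$ such that
\begin{equation}\label{eq:main}
\|D_hF-A\|_{p,U}\le N_1\Bigl(\frac\beta\alpha\Bigr)^{\nu}\|\dist(D_hF,\Sigma)\|_{p,U}.
\end{equation}
The constant $N_1$ depends only on $\G$, $\Sigma$ and $p$. If $\Sigma$ contains a reflection, then no estimate of this form holds on any domain.
\end{theorem}

The range of $p$ cannot be enlarged, since \eqref{eq:FJM} fails for $p=1$ \cite{CFM} and for $p=\infty$ (consider $z\mapsto ze^{i\varepsilon\log|z|}$ in the plane). The choices $\Sigma=K^+$ and $\Sigma=K$ lead to the next statement.

\begin{corollary}
Let $p$, $U$ and $F$ be as in Theorem~\ref{th:main}. If $\G$ has a Euclidean factor, assume that $\det DF$ does not change sign. Then for some $A\in K$
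$$
\|D_hF-A\|_{p,U}\le N_2\Bigl(\frac\beta\alpha\Bigr)^{\nu}\|\dist(D_hF,O(V_1))\|_{p,U},\qquad N_2=N_2(\G,p).
$$
\end{corollary}

Thus a group without a Euclidean factor cannot be folded, even approximately.

\begin{definition}[cf.\ \cite{I,IV}]
A mapping $F\in W^1_{1,\loc}(U,\G)$ belongs to $QI_L(U)$ if $L^{-1}|\xi|\le|D_hF(x)\xi|\le L|\xi|$ for almost all $x\in U$ and all $\xi\in V_1$.
\end{definition}

Such mappings are locally $L$-Lipschitz after a change on a null set.

\begin{theorem}\label{th:QI}
Let $U\subset\G$ be a John domain with radii $\alpha$ and $\beta$, let $\varepsilon>0$, and let $F\in QI_{1+\varepsilon}(U)$. If $\G$ has a Euclidean factor, assume that $\det DF$ does not change sign. Then there is an isometry $\varphi$ such that
\begin{equation}\label{eq:uni}
\sup_Ud(F,\varphi)\le N_3\,\beta\Bigl(\Bigl(\frac\beta\alpha\,\varepsilon\Bigr)^{1/s}+\varepsilon\Bigr),\qquad
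\sup_Ud^H(F,\varphi)\le N_3\frac{\beta^2}\alpha\,\varepsilon,
\end{equation}
and
\begin{equation}\label{eq:exp}
\int_U\exp\Bigl(\Bigl(\frac\alpha\beta\Bigr)^{\nu}\frac{N_4|D_hF-D_h\varphi|}{\varepsilon}\Bigr)dx\le2|U|.
\end{equation}
The constants $N_3,N_4>0$ depend only on $\G$.
\end{theorem}

The orders in $\varepsilon$ are sharp on every Carnot group (Section~\ref{sec:sharp}). For $\G=\mathbb H^n$ we have $s=2$ and $\nu=2n+2$, so Theorem~\ref{th:QI} contains the main theorems of \cite{I,IV}. It removes the sign condition of \cite{IV} and lowers the power in the exponential estimate from $\nu+1$ to $\nu$. (In those papers the factor is printed as $(\beta/\alpha)^{\nu+1}$. We read it as $(\alpha/\beta)^{\nu+1}$, because $\alpha$ may always be decreased.) We do not claim that the powers of $\beta/\alpha$ are optimal.

Theorem~\ref{th:main} follows from two local results. The first is the oriented case.

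\begin{theorem}\label{th:oriented}
Let $1<p<\infty$. For every ball $B$ and every $F\in W^1_{1,\loc}(B,\G)$,
$$
\min_{A\in K^+}\|D_hF-A\|_{p,B}\le N_5\|\dist(D_hF,K^+)\|_{p,B},\qquad N_5=N_5(\G,p).
$$
\end{theorem}

We follow the scheme of \cite{FJM}: truncation, harmonic approximation, linearization. The Euclidean truncation relies on Lipschitz extension, which is not available for mappings into $\G$. Also, the Piola identity provided by the pullback theorem of Kleiner, M\"uller and Xie \cite{KMX} requires $p\ge\nu-1$. To get around both obstacles we apply their centre of mass mollification at a variable scale, equal to the distance from a set where $F$ is Lipschitz. The resulting mappings are not contact, but they give a Piola identity with a controlled error.

The second result separates the two orientations. Put $\Sigma^\pm=\Sigma\cap K^\pm$, and let $\chi_F$ be the indicator of the set where $D_hF$ is closer to $\Sigma^-$ than to $\Sigma^+$.

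\begin{theorem}\label{th:phases}
Let $p$ and $\Sigma$ be as in Theorem~\ref{th:main}, with $\Sigma^-\ne\varnothing$. For every ball $B$ and every $F\in W^1_{1,\loc}(2B,\G)$,
$$
\min\Bigl\{\int_B\chi_F,\int_B(1-\chi_F)\Bigr\}\le N_6\int_{2B}\dist(D_hF,\Sigma)^p,\qquad N_6=N_6(\G,\Sigma,p).
$$
\end{theorem}

A bound for the minority phase is also the key step in \cite{CM,DS}. We obtain it from the degree of the mapping $x\mapsto x\cdot(\delta_tF(x))^{-1}$ with $t$ close to $1$, a group version of the resolvent of a nonexpansive mapping, together with a unique continuation argument.

Section~\ref{sec:aux} collects the background. Section~\ref{sec:smooth} contains the truncation and smoothing. Theorems~\ref{th:oriented} and~\ref{th:phases} are proved in Sections~\ref{sec:oriented} and~\ref{sec:phases}, and the global results in Section~\ref{sec:global}.

\section{Definitions and Auxiliary Results}\label{sec:aux}

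We identify $\G$ with $\g$ by the exponential map. Then $0$ is the unit, $x^{-1}=-x$, and Lebesgue measure is a Haar measure. Fix a $K$-invariant scalar product on $\g$ that extends the given one and makes the layers orthogonal. On bounded sets,
$$c|x-y|\le d(x,y)\le C|x-y|^{1/s}.$$
Unless stated otherwise, $c,C>0$ depend only on $\G$, $\Sigma$ and $p$.

Balls are taken in the metric $d$. We write $B_R=B(0,R)$, and $(h)_B$ for the mean of $h$ over $B$. The Hardy--Littlewood maximal operator is denoted by $\mathcal M$. Elements of $\g$ act as left-invariant vector fields. An orthonormal basis $X_1,\dots,X_m$ of $V_1$ defines the operators $\nabla_h$, $\Div_h$ and $\Delta_h=\sum X_a^2$. For a smooth $\Phi\colon\G\to\G$, let $\Phi'(x)\colon Y\mapsto\Phi^{-1}Y\Phi$ be its differential in the left-invariant frames.

\subsection{Sobolev mappings}\label{sec:sob}

A mapping $F$ belongs to $W^1_{p,\loc}(U,\G)$ if all the functions $d(F,y)$, $y\in\G$, belong to the horizontal Sobolev space $W^1_{p,\loc}(U)$, and their horizontal gradients have a common majorant in $L_{p,\loc}$. We use the following standard facts; see \cite{vod,KMX,HK}.

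(S1) Up to a null set, $F$ is absolutely continuous on almost all integral lines of each $X\in V_1$, and $F^{-1}XF=D_hF\,X\in V_1$. Here $D_hF$ is the horizontal Jacobi matrix of $f=\pi\circ F$. Moreover, $|\nabla_hd(F,y)|\le|D_hF|$.

(S2) For almost every $x$, the mappings $z\mapsto\delta_{1/r}(F(x)^{-1}F(x\delta_rz))$ converge locally in measure, as $r\to0$, to a graded endomorphism $DF(x)$ that extends $D_hF(x)$.

(S3) The Poincar\'e, Morrey and Rellich theorems hold on balls. In particular, if $D_hF_k$ is bounded in $L_p(B)$, $p>1$, then after left translations a subsequence of $F_k$ converges a.e.\ and in $L_p(B)$ to a Sobolev mapping $F$, and $D_hF_k\rightharpoonup D_hF$.

If $\dist(D_hF_k,K)\to0$ in $L_p$, then the limit in (S3) satisfies $|\nabla_hd(F,y)|\le1$, so it is locally $1$-Lipschitz.

Our local estimates are invariant under left translations of the values of $F$ and under the rescalings $F\mapsto\delta_{1/r}F(x\delta_r\,\cdot)$. By (S1), the \emph{displacement} $g(x)=F(x)x^{-1}$ satisfies
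\begin{equation}\label{eq:g}
g^{-1}Xg=\Ad_x(D_hF-I)X,\qquad X\in V_1.
\end{equation}

\begin{lemma}\label{lem:harm}
Let $1<p<\infty$. Suppose $w_k$ is bounded in $W^1_p(B_4)$ and $\Delta_hw_k=\Div_hh_k$, where $h_k\to0$ in $L_p(B_4)$. Then a subsequence converges in $W^1_p(B_2)$ to a smooth function.
\end{lemma}

\begin{proof}
Let $z_k$ be the convolution of $\Div_h(\one_{B_4}h_k)$ with the fundamental solution of $\Delta_h$. Singular integrals on $\G$ are bounded in $L_p$ \cite{folland}, so $z_k\to0$ in $W^1_p(B_4)$. The functions $w_k-z_k$ are $\Delta_h$-harmonic and bounded in $L_p(B_4)$. By hypoellipticity they are precompact in $C^\infty(B_4)$.
\end{proof}

Hypoellipticity also shows that a function with smooth horizontal derivatives is smooth.

\subsection{Isometries}

Le Donne and Ottazzi \cite[Theorem 1.1]{LDO} proved that a distance-preserving bijection between open subsets of $\G$ is the restriction of a mapping $x\mapsto a\cdot Ax$, with $a\in\G$ and $A\in K$.

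\begin{lemma}\label{lem:liouville}
Let $\Omega\subset\G$ be a domain.

{\rm(a)} If $F\colon\Omega\to\G$ is locally Lipschitz, $\pi\circ F$ is smooth, and $D_hF\in K$, then $D_hF$ is constant.

{\rm(b)} Let $S$ be a smooth field of skew-symmetric endomorphisms of $V_1$. If $v\in W^1_{1,\loc}(\Omega,\g)$ satisfies $Xv=\Ad_xS(x)X$ for all $X\in V_1$, then $S$ is constant.
\end{lemma}

\begin{proof}
(a) By (S1), the $V_i$-component of $XF$ is a polynomial in $D_hF$ and in the components of $F$ of degree less than $i$. By induction, $F$ is smooth. The matrix $F'$ is block triangular with diagonal part $DF$, so $F$ is a local diffeomorphism. It preserves lengths of horizontal curves, hence distances in small balls. Now apply \cite{LDO}.

(b) The function $v$ is smooth. Let $W$ be the vector field whose coordinates in the left-invariant frame are $\Ad_{x^{-1}}v(x)$. The commutator of vector fields is $[X,W]=\Ad_{x^{-1}}Xv=SX$. Since $S$ is skew-symmetric, the local flow $\phi_t$ of $W$ preserves the horizontal bundle and its scalar product. By \cite{LDO}, $D_h\phi_t$ is locally constant in $x$. The same is then true of $S=\partial_tD_h\phi_t|_{t=0}$.
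\end{proof}

\begin{lemma}\label{lem:K}
{\rm(a)} The reflections in $K$ are exactly the orthogonal reflections of $\g$ along central vectors $n\in V_1\setminus\{0\}$.

{\rm(b)} Every graded endomorphism $M$ satisfies $\dist(M,K)\le C\dist(M,O(V_1))$. If $\det M\ge0$, the same holds with $K^+$ in place of $K$.
\end{lemma}

\begin{proof}
(a) A reflection $R\in K$ is not the identity on $V_1$. Hence $Rn=-n$ for some nonzero $n\in V_1$, and $R$ fixes the orthogonal complement of $n$ in $\g$. For $Y\in V_1$ with $Y\perp n$ we get $[n,Y]=R[n,Y]=-[n,Y]$, so $n$ is central. Conversely, if $n\in V_1$ is central, then $\mathbb Rn$ and its orthogonal complement are ideals, and the reflection along $n$ is an automorphism.

(b) The distances differ by at most $2$, so we may assume that $\dist(M,O(V_1))$ is small. The graded endomorphisms form a closed set that meets $O(V_1)$ in $K$. Therefore $M$ is an automorphism close to $K$. Write $M=Ae^S$, where $A\in K$ and $S$ is a small element of a fixed complement to the Lie algebra of $K$ in the algebra of graded derivations. The map $S\mapsto S+S^t$ is injective on this complement. Thus, on $V_1$,
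$$|M-A|\le C|S|\le C|M^tM-I|\le C\dist(M,O(V_1)).$$
Finally, $\det A$ and $\det M$ have the same sign.
\end{proof}

\subsection{John domains}\label{sec:john}

Let $U$ be a John domain. Put $\Lambda=\beta/\alpha$ and $r_U(x)=\dist(x,\partial U)/100$. Along a curve from the definition we have
\begin{equation}\label{eq:john}
t\le100\Lambda\,r_U(\gamma(t)).
\end{equation}
By the Vitali lemma, $U$ is covered by balls $Q_i=B(x_i,r_U(x_i))$, $i\ge0$, such that $x_0=x_*$ and the balls $\frac15Q_i$, $i\ge1$, are disjoint. Intersecting balls have comparable radii. The balls $40Q_i$ lie in $U$ and have bounded overlap.

The next lemma is the usual Boman chain argument (cf.\ \cite{HK}), with the constants recorded.

\begin{lemma}\label{lem:chain}
Let $h$ be a locally integrable matrix function on $U$, let $A_i$ be matrices, and put $a_i=(|h-A_i|)_{2Q_i}$. For $1\le p<\infty$,
$$
\|h-A_0\|_{p,U}\le\Bigl(\sum_i\|h-A_i\|^p_{p,Q_i}\Bigr)^{1/p}+Cp\Lambda^\nu\Bigl(\sum_ia_i^p|Q_i|\Bigr)^{1/p},
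$$
where $C$ depends only on $\G$. In particular,
\begin{equation}\label{eq:chain}
\|h-A_0\|_{p,U}\le Cp\Lambda^\nu\Bigl(\sum_i\|h-A_i\|_{p,2Q_i}^p\Bigr)^{1/p}.
\end{equation}
\end{lemma}

\begin{proof}
If $Q_j$ meets $Q_k$, then $2Q_j\cap2Q_k$ contains a ball of comparable radius, so $|A_j-A_k|\le C(a_j+a_k)$. Among the balls that meet the curve from $x_i$ to $x_*$, choose a chain of distinct balls leading from $Q_i$ to $Q_0$. By \eqref{eq:john}, every ball $Q_j$ of this chain satisfies $Q_i\subset C\Lambda Q_j$. Hence
$$|A_i-A_0|\le C\sum_ja_j\one_{C\Lambda Q_j}\quad\text{on }Q_i.$$
For $\phi\ge0$ with $\|\phi\|_{p'}=1$ we have
$$
\sum_ja_j\int_{C\Lambda Q_j}\phi\le C\Lambda^\nu\sum_ja_j\int_{Q_j}\mathcal M\phi\le Cp\Lambda^\nu\Bigl\|\sum_ja_j\one_{Q_j}\Bigr\|_p,
$$
because $\|\mathcal M\phi\|_{p'}\le Cp$. Duality and bounded overlap finish the proof.
\end{proof}

\section{Truncation and smoothing}\label{sec:smooth}

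In this section $1<p<\infty$ and $F\in W^1_p(B_{20},\G)$.

\begin{lemma}\label{lem:trunc}
There is a compact set $E\subset\overline B_4$ with
$$|B_4\setminus E|\le C\|\dist(D_hF,K)\|_{p,B_{20}}^p$$
such that a representative of $F$ is $C$-Lipschitz on $E$, and $|D_hF|\le2$ a.e.\ on $E$.
\end{lemma}

\begin{proof}
Put $e=\one_{B_{20}}\dist(D_hF,K)$ and $E_0=\{x\in\overline B_4:\mathcal Me(x)\le1\}$. This set is closed. The weak type inequality for $\mathcal M(e^p)$ bounds $|B_4\setminus E_0|$. Since $|D_hF|\le1+e$, the means of $|D_hF|$ over balls in $B_{20}$ centred in $E_0$ are at most $2$.

Apply the Poincar\'e inequality and the usual telescoping sum to $d(F,y)$, with $y$ in a countable dense set. It follows that $F$ is $C$-Lipschitz on a subset of full measure in $E_0$. Let $E$ be the closure of this subset.
\end{proof}

\begin{lemma}\label{lem:displ}
Suppose $F$ is $C$-Lipschitz on a nonempty compact set $E\subset\overline B_4$. After a left translation of $F$, there is a $C$-Lipschitz function $g\colon(\overline B_4,d)\to(\g,|\cdot|)$ that equals $F(x)x^{-1}$ on $E$ and satisfies
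$$
\|g\|_{W^1_p(B_4)}\le C\bigl(\|D_hF-I\|_{p,B_4}+|B_4\setminus E|^{1/p}\bigr),\qquad
\|g\|_{\infty,B_4}\le C\|g\|_{1,B_4}^{1/(\nu+1)}.
$$
\end{lemma}

\begin{proof}
Translate $F$ so that it vanishes at a point of $E$. The coordinates of $F(x)x^{-1}$ are then bounded and Lipschitz on $E$. Extend them by McShane's theorem to obtain $g$. Identity \eqref{eq:g} holds a.e.\ on $E$, so
$$|\nabla_hg|\le C(|D_hF-I|+\one_{B_4\setminus E}).$$
Put $a=(g)_{B_4}$ and replace $F,g$ by $a^{-1}F,a^{-1}g$. Since $|a^{-1}g|\le C|g-a|$, the Poincar\'e inequality gives the first estimate. For the second, note that if $|g(x)|=\mu$, then $|g|\ge\mu/2$ on $B(x,c\mu)\cap B_4$. This set has measure at least $c\mu^\nu$.
\end{proof}

A compactly supported probability measure $\mu$ on $\G$ has a unique \emph{centre of mass} $a$, defined by $\int a^{-1}y\,d\mu(y)=0$. This equation is solved layer by layer, and $a$ is a polynomial in finitely many moments of $\mu$ \cite{KMX}. The centre of mass commutes with left translations and dilations.

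\begin{lemma}\label{lem:smooth}
Let the set $E$ of Lemma~\ref{lem:trunc} be nonempty. There are smooth mappings $\Phi_j\colon\G\to\G$ and positive functions $r_j$, $j\in\mathbb N$, with the following properties.

{\rm(a)} $d(\Phi_j(x),F(y))\le C(d(x,y)+1/j)$ for all $x\in\G$ and $y\in E$.

{\rm(b)} The derivatives at $z=0$ of the mappings
$$
\Phi_{j,x}(z)=\delta_{1/r}\bigl(\Phi_j(x)^{-1}\Phi_j(x\delta_rz)\bigr),\qquad r=r_j(x),
$$
are bounded by constants depending only on $\G$ and the order of the derivative. For almost every $x\in E$ they converge, as $j\to\infty$, to the corresponding derivatives of $z\mapsto DF(x)z$.
\end{lemma}

\begin{proof}
Fix an even smooth probability density $\varrho$ supported in $B_1$, with $\varrho(0)>0$. Put $b(x)=d(x,E)+1/j$ and
$$
r_j(x)=\int\varrho\bigl(\delta_{2/b(y)}(y^{-1}x)\bigr)b(y)^{1-\nu}dy.
$$
On the support of the integrand $d(x,y)<b(y)/2$, so $b(y)$ is comparable to $b(x)$. Hence $r_j$ is smooth and comparable to $b$. Moreover, $|Pr_j|\le C_Pr_j^{1-i}$ for each left-invariant differential operator $P$ homogeneous of degree $i$.

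Let $\widehat F(x)$ be the value of $F$ at a point of $E$ nearest to $x$, chosen in a Borel way. Then
\begin{equation}\label{eq:hat}
d(\widehat F(x),\widehat F(y))\le C(d(x,y)+d(x,E)).
\end{equation}
Let $\Phi_j(x)$ be the centre of mass of the image of $\varrho(y)\,dy$ under the mapping $y\mapsto\widehat F(x\delta_{r_j(x)}y)$.

Fix $x$, write $r=r_j(x)$, and put
$$
\widehat F_x(y)=\delta_{1/r}\bigl(\widehat F(x)^{-1}\widehat F(x\delta_ry)\bigr),\qquad\rho(z)=r_j(x\delta_rz)/r.
$$
By \eqref{eq:hat}, $\widehat F_x$ is uniformly bounded on $B_1$. Also $\rho(0)=1$, and the derivatives of $\rho$ at $0$ are uniformly bounded. By equivariance, the point
$$\Psi(z)=\delta_{1/r}(\widehat F(x)^{-1}\Phi_j(x\delta_rz))$$
is the centre of mass of the image under $\widehat F_x$ of the measure
$$
\varrho\bigl(\delta_{1/\rho(z)}(z^{-1}y)\bigr)\rho(z)^{-\nu}dy.
$$
So $\Psi$ is smooth. Each of its derivatives at $0$ is a fixed polynomial in integrals
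\begin{equation}\label{eq:moments}
\int_{B_1}P(\widehat F_x(y))\,k(y)\,dy,
\end{equation}
where $P$ is a monomial and $k$ is uniformly bounded. Since $\Phi_{j,x}=\Psi(0)^{-1}\Psi$, this gives the bounds in (b). The bound on $\Psi(0)$, together with \eqref{eq:hat}, gives (a).

Now let $x\in E$ be a density point of $E$ at which (S2) holds. Then $r_j(x)\to0$, and $\widehat F_x\to DF(x)$ boundedly and in measure on $B_1$. Replacing $\widehat F_x$ by $DF(x)$ therefore changes the integrals \eqref{eq:moments} by $o(1)$. After this replacement the centre of mass equals $DF(x)z$ for any function $\rho$, because $DF(x)$ is a linear homomorphism and $\varrho$ is even. This proves the convergence.
\end{proof}

\begin{lemma}[approximate Piola identity]\label{lem:piola}
The mapping $f=\pi\circ F$ satisfies, componentwise in $B_4$,
$$
\Delta_hf=\Div_hh,\qquad\|h\|_{p,B_4}\le C\|\dist(D_hF,K^+)\|_{p,B_{20}}.
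$$
\end{lemma}

\begin{proof}
Fix a unit vector $Y\in V_1$. Choose a basis $Y_1,\dots,Y_N$ of $\g$ with $Y_l\in V_{i_l}$. Since $V_1$ generates $\g$, we can write $Y_l=\sum_aP_{la}X_a$, where the $P_{la}$ are left-invariant operators homogeneous of degree $i_l-1$.

Let $\Phi\colon\G\to\G$ be smooth. The contraction of the volume form with $Y$ is a closed form, and so is its pullback under $\Phi$. This means that the vector field
$$\adj(\Phi')Y=\sum_lv_lY_l$$
is divergence free; here $\adj$ is the adjugate matrix on $\g$. Integrating by parts, we see that the horizontal field
$$
H[\Phi]=\sum_a\Bigl(\sum_lP_{la}^*v_l\Bigr)X_a
$$
satisfies $\Div_hH[\Phi]=0$.

The differential of $\delta_{1/r}(a\Phi(x\delta_rz))$, with $a$ and $r$ constant, is $\delta_r^{-1}\Phi'(x\delta_rz)\delta_r$. So this rescaling multiplies $v_l$ by $r^{1-i_l}$ and leaves $P_{la}^*v_l$ unchanged. Consequently $H[\Phi_j](x)=H[\Phi_{j,x}](0)$. For a graded endomorphism $M$ we have $H[M]=\adj(M)Y$.

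By Lemma~\ref{lem:smooth}(b), the fields $H[\Phi_j]$ are uniformly bounded and converge to $\adj(DF)Y$ a.e.\ on $E$. Let $H$ be a weak$^*$ limit point of these fields (if $E$ is empty, put $H=0$). Then
$$|H|\le C,\qquad\Div_hH=0,\qquad H=\adj(DF)Y\ \text{ a.e.\ on }E.$$
Therefore $\Delta_h\langle f,Y\rangle=\Div_h((D_hF)^tY-H)$.

For $A\in K^+$ we have $\adj(A)Y=A^tY$. The entries of $DF$ are polynomials in those of $D_hF$, and $D_hF$ is bounded on $E$. Hence
$$
|(D_hF)^tY-H|\le C\bigl(\dist(D_hF,K^+)+\one_{B_4\setminus E}\bigr)\quad\text{in }B_4.
$$
It remains to use the bound for $|B_4\setminus E|$.
\end{proof}

\section{Proof of Theorem \ref{th:oriented}}\label{sec:oriented}

Write $e=\dist(D_hF,K^+)$ and $\omega(B)=\min_{A\in K^+}\|D_hF-A\|_{p,B}$. We may assume that $e\in L_p$. We first show that for each $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{eq:almost}
\omega(B_1)\le C_\eta\|e\|_{p,B_{20}}+\eta\,\omega(B_{20})
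\end{equation}
for all $F\in W^1_p(B_{20},\G)$. Suppose not. Then there are mappings $F_k$ with
\begin{equation}\label{eq:contra}
\omega_k(B_1)>k\|e_k\|_{p,B_{20}}+\eta\,\omega_k(B_{20}).
\end{equation}
We pass to subsequences without changing notation.

\subsection{Step 1: compactness}

Since $\omega_k(B_1)\le\|e_k\|_{p,B_1}+C$, inequality \eqref{eq:contra} gives $\|e_k\|_{p,B_{20}}\to0$. By (S3) we may assume that $F_k$ converges to a locally $1$-Lipschitz mapping $F$. By Lemmas~\ref{lem:piola} and~\ref{lem:harm}, the mappings $f_k=\pi\circ F_k$ converge strongly in $W^1_p(B_2)$, and $\pi\circ F$ is smooth there. Thus $D_hF\in K^+$ in $B_2$, and $D_hF$ is constant by Lemma~\ref{lem:liouville}(a). It follows that $\omega_k(B_1)\to0$.

Put $\lambda_k=\omega_k(B_{20})$. By \eqref{eq:contra},
\begin{equation}\label{eq:lambda}
0<\lambda_k\to0,\qquad\|e_k\|_{p,B_{20}}\le\lambda_k/k,\qquad\omega_k(B_1)>\eta\lambda_k.
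\end{equation}
Composing $F_k$ with an element of $K^+$, we may assume that $\lambda_k=\|D_hF_k-I\|_{p,B_{20}}$.

\subsection{Step 2: linearization}

Let $w_k$ be $(f_k-\pi)/\lambda_k$ minus its mean over $B_4$. This sequence is bounded in $W^1_p(B_4)$. Since $\Delta_h\pi=0$, Lemma~\ref{lem:piola} and \eqref{eq:lambda} show that Lemma~\ref{lem:harm} applies to it. Hence
\begin{equation}\label{eq:S}
\frac{D_hF_k-I}{\lambda_k}\to S\quad\text{in }L_p(B_2)\text{ and a.e.},
\end{equation}
where $S$ is smooth. We may also assume that $e_k/\lambda_k\to0$ a.e. Then $S(x)$ is tangent to $K$ at $I$, and in particular it is skew-symmetric.

Let $E_k$ and $g_k$ be given by Lemmas~\ref{lem:trunc} and~\ref{lem:displ}. We have $|B_4\setminus E_k|^{1/p}=o(\lambda_k)$. So $g_k/\lambda_k$ is bounded in $W^1_p(B_4)$, and $g_k\to0$ uniformly. Let $v$ be a weak limit of $g_k/\lambda_k$.

For $X\in V_1$ we have $g_k^{-1}Xg_k=Xg_k+O(|g_k|\,|Xg_k|)$. This expression is given by \eqref{eq:g} a.e.\ on $E_k$, and it is bounded outside $E_k$. Dividing by $\lambda_k$ and passing to the limit, we obtain
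$$Xv=\Ad_xS(x)X\quad\text{in }B_2.$$
By Lemma~\ref{lem:liouville}(b), $S$ is constant. Now $e^{\lambda_kS}\in K^+$, and \eqref{eq:S} gives
$$
\omega_k(B_1)\le\|D_hF_k-e^{\lambda_kS}\|_{p,B_1}=o(\lambda_k).
$$
This contradicts \eqref{eq:lambda} and proves \eqref{eq:almost}.

\subsection{Step 3: absorption}

Regard the ball $B$ as a John domain with $\Lambda=1$. Apply \eqref{eq:almost}, rescaled, to each ball $2Q_i$, and use \eqref{eq:chain}. By bounded overlap, $\sum\omega(40Q_i)^p\le C\omega(B)^p$. Hence
$$
\omega(B)\le C\,C_\eta\|e\|_{p,B}+C\eta\,\omega(B),
$$
where $C$ does not depend on $\eta$. Since $\omega(B)$ is finite, the choice $\eta=1/(2C)$ proves Theorem~\ref{th:oriented}.

\medskip
The theorem remains true with $\Sigma^+$ in place of $K^+$, because
$$\dist(A,\Sigma^+)\le|A-D_hF|+\dist(D_hF,\Sigma^+).$$
Composing $F$ with an element of $\Sigma^-$, we get it for $\Sigma^-$ as well.

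\section{Proof of Theorem \ref{th:phases}}\label{sec:phases}

In this section $e_F=\dist(D_hF,\Sigma)$. Let $A_F(x)$ be a measurable choice of a point of $\Sigma$ nearest to $D_hF(x)$, lying in $\Sigma^-$ exactly when $\chi_F(x)=1$. Note that
\begin{equation}\label{eq:wells}
\dist(D_hF,\Sigma^+)\le e_F+2\chi_F,\qquad\dist(D_hF,\Sigma^-)\le e_F+2(1-\chi_F).
\end{equation}

\begin{definition}
Let $\Omega$ be a ball or all of $\G$. We call $(F,\chi)$ a \emph{limit pair} on $\Omega$ if there are Sobolev mappings $F_k$, defined on open sets exhausting $\Omega$, such that
$$e_{F_k}\to0\ \text{ in }L_{p,\loc},\qquad F_k\to F\ \text{ a.e.},\qquad\chi_{F_k}\to\chi\ \text{ weakly}^*.$$
\end{definition}

\noindent\textbf{Properties of limit pairs.}

1) By (S3), every sequence with $e_{F_k}\to0$ in $L_{p,\loc}$ generates a limit pair, after left translations and passage to a subsequence.

2) The class of limit pairs is invariant under rescalings, and under composing $F$ with left translations and with elements of $\Sigma^+$.

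3) $F$ is locally $1$-Lipschitz, $0\le\chi\le1$, and $A_{F_k}\to D_hF$ weakly$^*$.

4) If $\overline B\subset\Omega$ and $1<\sigma\le p$, then there is $A\in\Sigma^+$ with
$$\|D_hF-A\|_{\sigma,B}\le C_\sigma\Bigl(\int_B\chi\Bigr)^{1/\sigma}.$$
This follows from Theorem~\ref{th:oriented} for $F_k$, inequality \eqref{eq:wells} and lower semicontinuity.

\subsection{Step 1: a degree estimate}

\begin{lemma}\label{lem:degree}
Let $(F,\chi)$ be a limit pair on a domain containing $\overline B_{20}$. If the number $\mu=\sup_{B_3}|F(x)-x|$ is sufficiently small, then
$$
\int_{B_1}\chi\le C\mu\int_{B_3}|F(x)-x|\,dx.
$$
\end{lemma}

\begin{proof}
For small $\tau>0$ put $t=1-\tau$ and
$$
w(M)=\frac{\det(I-\delta_tM)}{\det(I-\delta_t)},\qquad M\in\operatorname{End}(\g).
$$
If $A\in K$, then $w(A)$ is the product of the numbers $|1-t^i\zeta|/(1-t^i)$, where $i=1,\dots,s$ and $\zeta$ runs over the eigenvalues of $A$ on $V_i$. Each factor is at least $1$, since $|\zeta|=1$.

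An element of $\Sigma^-$ is not the identity and not a reflection. So it has at least two eigenvalues different from $1$, counted with multiplicity. By compactness of $\Sigma^-$, two of them satisfy $|\zeta-1|\ge c$. For small $\tau$ we obtain
\begin{equation}\label{eq:w}
w\ge1\ \text{ on }\Sigma^+,\qquad w\ge1+c\tau^{-2}\ \text{ on }\Sigma^-.
\end{equation}

For a mapping $\Phi$ put
$$\Theta_\Phi(x)=\tau^{-1}\bigl(x\cdot(\delta_t\Phi(x))^{-1}\bigr)\in\g.$$
If $\Phi$ is smooth, the differential of $x\cdot(\delta_t\Phi(x))^{-1}$ is $\Ad_{\delta_t\Phi(x)}(I-\delta_t\Phi')$. So the Jacobian of $\Theta_\Phi$ equals $\tau^{-N}\det(I-\delta_t\Phi')$.

The $V_i$-component of $\Theta_{\id}(x)$ is $\tau^{-1}(1-t^i)x_i$ plus a polynomial in $\tau,x_1,\dots,x_{i-1}$, and $1\le\tau^{-1}(1-t^i)\le i$. Thus $\Theta_{\id}$ is a polynomial diffeomorphism whose inverse has coefficients bounded uniformly in $\tau$. Put $\Xi_\Phi=\Theta_{\id}^{-1}\circ\Theta_\Phi$. Its Jacobian is $w(\Phi')$, and
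\begin{equation}\label{eq:Xi}
|\Xi_\Phi(x)-x|\le C\tau^{-1}|\Phi(x)-x|\qquad\text{if }x\in\overline B_3\text{ and }|\Phi(x)-x|\le\tau.
\end{equation}

Fix $\psi\in C_0^\infty(B_2)$ with $0\le\psi\le1$ and $\psi=1$ on $B_{3/2}$. By \eqref{eq:Xi} there is $c_1>0$ with the following property. If $|\Phi(x)-x|\le c_1\tau$ on $\overline B_3$, then $\Xi_\Phi(B_1)\subset B_{3/2}$, and the linear homotopy from $\Xi_\Phi$ to $\id$ keeps $\partial B_3$ away from $\overline B_2$. For a smooth $\Phi$ of this kind, the degree formula gives
\begin{equation}\label{eq:deg}
\int_{B_3}\psi(\Xi_\Phi)\,w(\Phi')\,dx=\int\psi\,dx.
\end{equation}

Take a small $\tau>\mu/c_1$. Let $F_k$ generate $(F,\chi)$, and let $E_k$ be the sets from Lemma~\ref{lem:trunc}, so that $|B_4\setminus E_k|\to0$. Let $\Phi^k$ be the smoothing of $F_k$ from Lemma~\ref{lem:smooth} with a large index $j=j(k)\ge k$.

For each $\epsilon>0$ and large $k$, every point of $\overline B_3$ is within $\epsilon$ of a point $y\in E_k$ with $d(F_k(y),F(y))<\epsilon$. By part (a) of that lemma, $\Phi^k\to F$ uniformly on $\overline B_3$.

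The function $w$ is invariant under conjugation by dilations. By part (b), the functions $w((\Phi^k)')$ are therefore uniformly bounded. If $j(k)$ is large enough, they differ from $w(DF_k)$, and hence from $w(A_{F_k})$, by terms tending to zero in measure on $B_3$. Passing to the limit in \eqref{eq:deg} and using \eqref{eq:w}, we get
$$
\int_{B_3}\psi(\Xi_F)(1+c\tau^{-2}\chi)\,dx\le\int\psi\,dx.
$$
Since $\psi(\Xi_F)=1$ on $B_1$, it follows from \eqref{eq:Xi} that
$$
c\tau^{-2}\int_{B_1}\chi\le\int_{B_3}|\psi(\Xi_F)-\psi|\le C\tau^{-1}\int_{B_3}|F(x)-x|\,dx.
$$
Now let $\tau$ decrease to $\mu/c_1$.
\end{proof}

\subsection{Step 2: a phase of small density is absent}

\begin{lemma}\label{lem:eps}
There is $\eta\in(0,1)$ with the following property. If $(F,\chi)$ is a limit pair on $\Omega$, $B\subset\Omega$ is a ball, and $(\chi)_B\le\eta$, then $\chi=0$ a.e.\ in $\frac12B$.
\end{lemma}

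\begin{proof}
Fix $\sigma\in(1,p]$ so close to $1$ that
$$\kappa:=\frac{\nu+2}{\sigma(\nu+1)}-1>0.$$
Suppose that $\overline B_{20}\subset\Omega$ and that $q=(\chi)_{B_{20}}$ is small. By properties 2 and 4 we may assume that $\|D_hF-I\|_{\sigma,B_4}\le Cq^{1/\sigma}$. Apply Lemma~\ref{lem:displ} with $E=\overline B_4$ and exponent $\sigma$. Since $|F(x)-x|\le C|g(x)|$, after a left translation we have
$$
\|F-\id\|_{1,B_3}\le Cq^{1/\sigma},\qquad\|F-\id\|_{\infty,B_3}\le Cq^{1/(\sigma(\nu+1))}.
$$
Lemma~\ref{lem:degree} gives $(\chi)_{B_1}\le Cq^{1+\kappa}$. By rescaling, there is $\eta_1\in(0,1)$ such that
$$
(\chi)_{B(x,r/20)}\le\tfrac12(\chi)_{B(x,r)}\qquad\text{whenever }\overline{B(x,r)}\subset\Omega\text{ and }(\chi)_{B(x,r)}\le\eta_1.
$$
Put $\eta=2^{-\nu}\eta_1$, and let $B$ have radius $R$. For each $x\in\frac12B$ we can iterate the last inequality, starting from $r=R/2$. The Lebesgue differentiation theorem gives the result.
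\end{proof}

\subsection{Step 3: half-spaces}

\begin{lemma}\label{lem:half}
Let $(F,\chi)$ be a limit pair on $\G$, and let $n\in V_1$ be a unit vector. If $\chi=0$ a.e.\ in $\Pi=\{x:\langle\pi(x),n\rangle<0\}$, then $\chi=0$ a.e.\ in $\G$.
\end{lemma}

\begin{proof}
By property 4, $D_hF$ is a constant element of $\Sigma^+$ in $\Pi$. By property 2 and \eqref{eq:g} we may assume that $F=\id$ in $\Pi$. The mapping $F$ is $1$-Lipschitz on $\G$, so
\begin{equation}\label{eq:bounded}
d(F(x),x)\le2d(x,\Pi)\le2|\langle\pi(x),n\rangle|.
\end{equation}

Let $X\in V_1$ be a unit vector with $\langle X,n\rangle<0$. For large $t$ the point $x\exp tX$ lies in $\Pi$. With $f=\pi\circ F$ this gives
$$
|f(x)-\pi(x)-tX|\le d\bigl(F(x),F(x\exp tX)\bigr)\le t.
$$
Letting $t\to\infty$, we find $\langle f(x)-\pi(x),X\rangle\ge0$. This holds for all such $X$, so $f-\pi=\phi\,n$ for a scalar function $\phi$.

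Let $Y\in V_1$ with $Y\perp n$. Then $(D_hF)^tY=Y$, so $A_{F_k}^tY\to Y$ weakly. All these vectors have the same length, so the convergence is strong in $L_{2,\loc}$. The only orthogonal maps of $V_1$ that fix every such $Y$ are $I$ and $R=I-2n\otimes n$. Thus $A_{F_k}$ approaches $\Sigma\cap\{I,R\}$ locally in measure.

Suppose $\chi\not\equiv0$. Then $R\in\Sigma^-$ and $D_hF=(1-\chi)I+\chi R$. In particular $\phi\not\equiv0$, and $D_hF\,Y=Y$ for $Y\perp n$. The last identity gives
$$F(x\exp tY)=F(x)\exp tY$$
for almost all lines, and for all lines by continuity. The right side of \eqref{eq:bounded} is constant along such a line. Therefore
$$
\exp(-tY)\,x^{-1}F(x)\,\exp(tY)
$$
is bounded for $t\in\mathbb R$. Its $V_2$-component equals a constant minus $t\phi(x)[Y,n]$. Choosing $x$ with $\phi(x)\ne0$, we get $[Y,n]=0$ for all $Y\perp n$.

So $n$ is central, and $R$ is a reflection by Lemma~\ref{lem:K}(a). This contradicts the assumption on $\Sigma$.
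\end{proof}

\subsection{Step 4: unique continuation}

\begin{lemma}\label{lem:uc}
Let $(F,\chi)$ be a limit pair on $\Omega$. If $\chi=0$ a.e.\ in some ball, then $\chi=0$ a.e.\ in $\Omega$.
\end{lemma}

\begin{proof}
Let $O$ be the largest open subset of $\Omega$ on which $\chi=0$ a.e., and suppose $O\ne\Omega$. We first touch $\Omega\setminus O$ by a noncharacteristic surface, as in Bony's proof of the maximum principle \cite{bony}.

By Chow's theorem, $\Omega$ contains a segment $\{y\exp tX:0\le t\le T\}$, $X\in V_1$, that starts in $O$ and ends outside $O$. Use the coordinates $(t,z)\mapsto yz\exp tX$, where $z\in\g$ and $z\perp X$. Choose $\rho$ so small that the cylinder $\{0\le t\le T,\ |z|\le\rho\}$ lies in $\Omega$ and its base $\{t=0\}$ lies in $O$. Let $x_0$ minimize
$$\theta=t+2T|z|^2/\rho^2$$
over the part of the cylinder outside $O$. Then $\theta(x_0)\le T$, and at $x_0$ we have $t>0$ and $|z|<\rho$. So, near $x_0$, the set $\{\theta<\theta(x_0)\}$ lies in the cylinder and hence in $O$. Also $\nabla_h\theta(x_0)\ne0$, since $X\theta=1$.

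Because $x_0\notin O$, Lemma~\ref{lem:eps} gives $(\chi)_{B(x_0,r)}>\eta$ for all small $r$. Choose $r_i\to0$ so that the functions $z\mapsto\chi(x_0\delta_{r_i}z)$ converge weakly$^*$ to some $\chi_\infty$. Then $(\chi_\infty)_{B_1}\ge\eta$, while $\chi_\infty=0$ in the half-space $\{\langle\pi(z),\nabla_h\theta(x_0)\rangle<0\}$.

Rescale $F_{k(i)}$ at $x_0$ by the factor $r_i$, with $k(i)$ growing sufficiently fast. By property 1, these mappings generate a limit pair $(F_\infty,\chi_\infty)$ on $\G$. This contradicts Lemma~\ref{lem:half}.
\end{proof}

\subsection{Step 5: covering}

We claim that there is $\varepsilon_0>0$ such that, for every ball $B'$ and every Sobolev mapping $F$ on $B'$,
\begin{equation}\label{eq:gap}
(\chi_F)_{B'}=\eta\quad\Longrightarrow\quad(e_F^p)_{B'}\ge\varepsilon_0.
\end{equation}
Otherwise, rescaling and property 1 would give a limit pair on $B_1$ with $(\chi)_{B_1}=\eta$. Lemmas~\ref{lem:eps} and~\ref{lem:uc} would then force $\chi=0$, which is absurd.

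Let $B$ have radius $r$. We may assume that $\int_{2B}e_F^p<\varepsilon_0|B|$, since otherwise the theorem is trivial. The function $(x,\rho)\mapsto(\chi_F)_{B(x,\rho)}$ is continuous. By \eqref{eq:gap}, it does not take the value $\eta$ for $\rho=r$ and $x\in B$. So either $(\chi_F)_{B(x,r)}<\eta$ for all $x\in B$, or $(\chi_F)_{B(x,r)}>\eta$ for all $x\in B$.

In the first case put $Z=B\cap\{\chi_F=1\}$, and in the second put $Z=B\cap\{\chi_F=0\}$. For almost every $x\in Z$, the Lebesgue theorem and continuity give $\rho<r$ with $(\chi_F)_{B(x,\rho)}=\eta$. By \eqref{eq:gap}, $\mathcal M(\one_{2B}e_F^p)\ge\varepsilon_0$ a.e.\ on $Z$. The weak type inequality gives
$$|Z|\le C\int_{2B}e_F^p,$$
which proves Theorem~\ref{th:phases}.

\section{Global rigidity}\label{sec:global}

\subsection{Proof of Theorem \ref{th:main} and the Corollary}

Suppose $\Sigma$ contains no reflections, and let $2B\subset U$. If $\Sigma^-\ne\varnothing$, then Theorem~\ref{th:phases} and \eqref{eq:wells} give
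$$\|\dist(D_hF,\Sigma^\pm)\|_{p,B}\le C\|\dist(D_hF,\Sigma)\|_{p,2B}$$
for one of the two signs. If $\Sigma^-=\varnothing$, this is trivial with the plus sign. By Theorem~\ref{th:oriented} for $\Sigma^\pm$, there is $A_B\in\Sigma$ with
$$
\|D_hF-A_B\|_{p,B}\le C\|\dist(D_hF,\Sigma)\|_{p,2B}.
$$
Apply this to the balls $B=2Q_i$. Then \eqref{eq:chain} and bounded overlap give \eqref{eq:main}.

Suppose now that $\Sigma$ contains the reflection $R$ along $n$. Put $F(x)=x$ if $\langle\pi(x),n\rangle\le0$, and $F(x)=Rx$ otherwise. The two formulas agree on the separating hyperplane, so $F$ is $1$-Lipschitz. Its horizontal differential takes the values $I$ and $R$. After a translation of the variable, both values occur on open subsets of any given domain. Then the right side of \eqref{eq:main} vanishes and the left side does not.

The Corollary follows from Lemma~\ref{lem:K}. If $\G$ has no Euclidean factor, take $\Sigma=K$. Otherwise, compose $F$ with a reflection if necessary to make $\det DF\ge0$, and take $\Sigma=K^+$.

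\subsection{Proof of Theorem \ref{th:QI}}

Here all constants depend only on $\G$. We have $\dist(D_hF,O(V_1))\le\varepsilon$ a.e. By the Corollary with $p=2$, each ball $B\subset U$ has a matrix $A_B\in K$ with
\begin{equation}\label{eq:bmo}
(|D_hF-A_B|)_B\le C\varepsilon.
\end{equation}
The John--Nirenberg inequality \cite{buckley} then gives
\begin{equation}\label{eq:JN}
\|D_hF-A_B\|_{p,B}\le Cp\,\varepsilon|B|^{1/p}\qquad\text{for }p\ge1\text{ and }20B\subset U.
\end{equation}
Put $A_i=A_{2Q_i}$ and $\varphi(x)=F(x_*)\cdot A_0(x_*^{-1}x)$. The first inequality of Lemma~\ref{lem:chain} yields
$$
\|D_hF-A_0\|_{p,U}\le Cp\Lambda^\nu\varepsilon|U|^{1/p}\qquad\text{for all }p\ge1.
$$
Summing the exponential series, we obtain \eqref{eq:exp}.

To prove \eqref{eq:uni}, normalize so that $\beta=1$, $x_*=0$ and $\varphi=\id$. For $x\in U$ we then have $d(x,0)\le1$ and $d(F(x),0)\le1+\varepsilon$. This settles the case $\varepsilon\ge1$.

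Let $\varepsilon<1$. The displacement $g(x)=F(x)x^{-1}$ is bounded, $g(0)=0$, and $|\nabla_hg|\le C|D_hF-I|$ by \eqref{eq:g}. Fix $x\in U$ and its curve $\gamma\colon[0,l]\to U$. Put
$$t_0=l,\qquad r_k=r_U(\gamma(t_k)),\qquad t_{k+1}=\max\{t_k-r_k,0\},$$
and stop at the first $n$ with $t_n=0$. Let $P_k=B(\gamma(t_k),2r_k)$, so that $P_0=2Q_0$.

Consecutive balls $P_k$ have comparable radii and contain a common ball of comparable radius. By \eqref{eq:bmo}, $|A_{P_k}-I|\le Ck\varepsilon$. Morrey's inequality and \eqref{eq:JN} with $p=\nu+1$ give
$$|g(\gamma(t_{k+1}))-g(\gamma(t_k))|\le C(k+1)\varepsilon r_k.$$
Since $r_U$ is $1$-Lipschitz, for $i<n$ we have
$$
\sum_{k=i}^{n-1}r_k\le t_i+r_{n-1}\le2t_i+r_i.
$$
The right side is at most $C\Lambda r_i$ by \eqref{eq:john}, and for $i=0$ it is at most $C$. Therefore
$$
|g(x)|\le C\varepsilon\sum_{i=0}^{n-1}\sum_{k=i}^{n-1}r_k\le C\varepsilon\Lambda\sum_{i=0}^{n-1}r_i\le C\Lambda\varepsilon.
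$$
Finally,
$$d^H(F(x),x)\le|g(x)|,\qquad d(F(x),x)=d(0,x^{-1}g(x)x)\le C|g(x)|^{1/s}.$$
This proves \eqref{eq:uni}.

\subsection{Sharpness}\label{sec:sharp}

As in \cite{I,IV}, the example is the dilation $F=\delta_{1+\varepsilon}$ on $B_1$. For any isometry $\varphi(x)=a\cdot Ax$ we have $|D_hF-A|\ge\varepsilon$. Comparing the values at $0$ and at a point of $V_1$ gives $\sup d^H(F,\varphi)\ge c\varepsilon$.

Fix a nonzero $Z\in V_s\cap B_1$. The vector $AZ$ is central, so $d(\varphi(Z),AZ)=d(\varphi(0),0)$. Also $|AZ|=|Z|$. Hence
$$
2\sup_{B_1}d(F,\varphi)\ge d\bigl((1+\varepsilon)^sZ,AZ\bigr)\ge c\bigl((1+\varepsilon)^s-1\bigr)^{1/s}\ge c(\varepsilon^{1/s}+\varepsilon).
$$

\end{document}
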